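\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\title{On the Condensate of Bosonized Electrons\\
and the Screening of Anyons in the Laughlin State}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ito has argued that the Bose condensate of the Chern-Simons theory of the
fractional quantum Hall effect is an artifact of a gauge, and that the physical
objects are anyons. The usual calculations behind this picture assume that
Laughlin's plasma screens fractional charges. We prove that it does so at every
temperature, in the following sense: up to a bounded error, the free energy of
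the plasma with point charges inserted depends only on the total charge. This
holds on the sphere and in the bulk of the planar droplet, with no assumption
of a spectral gap or of decay of correlations.

The first application is to the bosonized electrons. At every filling $1/m$,
their density matrix is bounded above and below by multiples of
$(1+|x-y|)^{-m/2}$, the law predicted by Girvin and MacDonald. The largest
condensate that any singular gauge transformation can produce from $N$
particles has size $N^{1-m/4}$ for $m<4$, size $\log N$ for $m=4$, and bounded
size for $m>4$. The last application is to the vortices. For every $m$ we
obtain the charge $1/m$ and the exchange phase $\pi/m$, as logarithmic averages
over the radius.
\end{abstract}

Two properties of the Laughlin wave function \cite{Laughlin} underlie its
description by a Chern-Simons field. (A) When its phases are gauged away, it
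becomes a state of bosons with slowly decaying off-diagonal correlations.
(B) Its vortices are anyons of fractional charge. Ito \cite{Ito} held, on
grounds of gauge invariance, that the condensate associated with (A) is
unphysical and that the anyons of (B) are physical. We shall determine how large
the condensate can be in any gauge, and we shall derive (A) and (B) from a
single estimate.

We treat the plane and the sphere \cite{Haldane} together and call either of
them $M$. The distance $|x-y|$ is Euclidean (chordal on the sphere), integrals
are taken with respect to area, and $d(x,y)=1+|x-y|$. In units in which the
particle density is one, the radius $R$, the curvature $\kappa$, the confining
potential $Q$ and the bulk $B$ are
\[
\begin{array}{lllll}
\text{plane:} & \pi R^2=N, & \kappa=0, & Q(x)=\pi|x|^2/2, & B=\{|x|\le\theta R\},\\[2pt]
\text{sphere:} & 4\pi R^2=N, & \kappa=R^{-2}, & Q=0, & B=M,
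\end{array}
\]
where $0<\theta<1$ is fixed. The Laughlin state $\Psi_m$ of $N$ particles at
filling $1/m$ satisfies
\[
|\Psi_m|^2=\prod_{i<j}|x_i-x_j|^{\beta}\prod_i e^{-\beta Q(x_i)},\qquad \beta=2m .
\]
Throughout, $N$ is large. Positive constants $c,C$ may depend on $\beta$,
$\theta$ and other parameters declared fixed, but never on $N$ or on positions.
We write $A\asymp A'$ for $cA'\le A\le CA'$.

A singular gauge transformation multiplies $\Psi_m$ by a phase that depends on
all the coordinates. The result is a function $\Psi$ with $|\Psi|=|\Psi_m|$,
whose one-body density matrix is
\[
\gamma_\Psi(x,y)=\frac{N}{\|\Psi\|^2}\int
\Psi(x,x_2,\dots,x_N)\,\overline{\Psi(y,x_2,\dots,x_N)}\,dx_2\cdots dx_N .
\]
The bosonized state, which corresponds to the background-boson gauge of
Ref.~\cite{Ito}, is $\Psi=|\Psi_m|$. We denote its density matrix by $\gamma$.
Let $n_0$ be the supremum of the occupation number
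$\langle v,\gamma_\Psi v\rangle$ over all $\Psi$ with $|\Psi|=|\Psi_m|$ and all
normalized orbitals $v$ supported in $B$.

\begin{theorem}\label{t:cond}
For every $m\ge1$ and all $x,y\in B$,
\[
\gamma(x,y)\asymp d(x,y)^{-m/2},\qquad\qquad
n_0\asymp\begin{cases}N^{1-m/4},&m<4,\\ \log N,&m=4,\\ 1,&m>4.\end{cases}
\]
The supremum over $\Psi$ is attained by the bosonized state.
\end{theorem}

Thus at filling $1/3$ the best gauge puts about $N^{1/4}$ particles in one
orbital, and at filling $1/5$ only a bounded number.

The reason lies in the classical plasma. Take $n$ mobile particles and any
finite number of test charges $q_a\ge0$ at points $y_a\in B$, which may be
close or coincide. Including the energy of the test charges themselves, the
partition function is
\begin{multline*}
\cZ_n(q;y)=\prod_{a<a'}d(y_a,y_{a'})^{\beta q_aq_{a'}}\prod_a e^{-\beta q_aQ(y_a)}\\
\times\frac1{n!}\int_{M^n}\prod_{i<j}|x_i-x_j|^\beta
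\prod_{i,a}|x_i-y_a|^{\beta q_a}\prod_i e^{-\beta Q(x_i)}\,dx_i .
\end{multline*}
We write $\cZ_n$ when there are no test charges.

\begin{theorem}\label{t:screen}
Fix any real $\beta>0$ and $\Lambda\ge1$. Consider systems with
$|n-N|\le\Lambda$ and $\sum_aq_a\le\Lambda$. For any two of them,
\begin{equation}\label{e:screen}
\cZ_n(q;y)\asymp\cZ_{n'}(q';y')\qquad\text{whenever}\qquad
n+\sum_aq_a=n'+\sum_aq'_a .
\end{equation}
On the sphere one has in addition, with $t=\sum_aq_a$,
\begin{equation}\label{e:FH}
\cZ_N(q;y)\asymp\big(2R/\sqrt e\,\big)^{\beta(Nt+t^2/2)}\,\cZ_N .
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:cond} from Theorem \ref{t:screen}]
In the integral for $\gamma$, one particle is split into two half charges:
\[
\gamma(x,y)=d(x,y)^{-\beta/4}\,\cZ_{N-1}(\tfrac12,\tfrac12;x,y)/\cZ_N .
\]
The first claim follows from \eqref{e:screen}. Since $|\gamma_\Psi|\le\gamma$
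pointwise, we have
$\langle v,\gamma_\Psi v\rangle\le\langle|v|,\gamma|v|\rangle$, so $n_0$ is the
norm of $\gamma$ on $L^2(B)$. This norm is at most
$\sup_{x\in B}\int_B\gamma(x,y)\,dy$ by Schur's test. It is at least
$\inf_{x\in B}\int_B\gamma(x,y)\,dy$, as a constant $v$ shows. Both bounds are
comparable to $\int_0^R(1+r)^{-m/2}\,r\,dr$.
\end{proof}

The exponent $m/2$ was found by Girvin and MacDonald \cite{GM}, who used this
same splitting and took screening as a physical input. Their work led to the
Ginzburg-Landau theories \cite{ZHK,Read}. (Read's order parameter changes the
modulus of the wave function, so Theorem~\ref{t:cond} does not restrict it.)
Pitaevskii and Stringari \cite{PS} excluded a macroscopic condensate by an
uncertainty inequality, given the long-wavelength form of the structure factor.
Screening is also the hypothesis in the standard derivations of anyon
statistics \cite{ASW,BGN}.

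Rigorous results on point charges have centered on the determinantal case
$\beta=2$, that is, $m=1$. There the Fisher--Hartwig asymptotics for
well-separated charges are known with their exact constants \cite{WW,BDHK,KL}.
For general $\beta$, smooth linear statistics are known to be asymptotically
Gaussian \cite{LS,BBNY}. The closest work that we have consulted is that of
Lambert, Lebl\'e and Zeitouni \cite{LLZ}, extended by Peilen \cite{Peilen}. They
estimate exponential moments of a regularized potential at every $\beta$, and
they remark that the quasiparticle problem needs more precision than they
obtain. Theorem~\ref{t:screen} treats true point charges, at all separations
and every $\beta$, with a bounded error in the free energy. In particular,
\eqref{e:FH} extends the Fisher--Hartwig formula for positive powers on the
sphere to all temperatures, up to bounded factors.

A different line of work has recently produced a spectral gap at filling $1/3$
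\cite{Gap}. There are also recent preprints on the planar gap and plasma
correlations \cite{Kim}, on the charge and exchange of two quasiholes on the
sphere \cite{Peng}, on a fluid phase of the plasma \cite{BL}, and on its
vacancies and interstitials \cite{Thoma26}. We know these four only by their
titles. They may overlap with our results for integer charges or for particular
$m$ or $\beta$, and they may be sharper there. We use none of them.

The proof of Theorem~\ref{t:screen} has two parts. A test charge of size one is
equivalent to a mobile particle, so two-sided bounds on the density give
screening of integer charges. We then show that the logarithm of the partition
function is convex in the charges up to a bounded error, which carries the
estimate from integers to fractions. The upper density bound is due, in the
plane, to Thoma \cite{Thoma25}, and we adapt his mean-value argument. The lower
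bound uses random Lagrange polynomials in the manner of Ameur and Romero
\cite{Ameur,AR}. The convexity estimate is an inhomogeneous form of a familiar
fact: cyclotron motion bounds the structure factor of a lowest-Landau-level
state from below \cite{GMP}. Our contribution is to combine these ideas so as
to reach fractional charges. All the steps are proved below.

\medskip
We begin by smearing the test charges. With $s=|x-y|^2$, put
\[
k_y(x)=\int_s^\infty\frac{dt}{2t(1+t)^2},\qquad
\sigma_y(x)=\frac{2+\kappa(1-s)/4}{\pi(1+s)^3},
\]
\[
f_y(x)=\log|x-y|+k_y(x)=\frac12\log(1+s)-\frac1{2(1+s)} .
\]
In both geometries the radial area element is $\pi\,ds$, and
$\Delta h(s)=\big((4s-\kappa s^2)h'(s)\big)'$. Direct calculation gives
\begin{gather}
\Delta\log|\cdot-y|=2\pi\delta_y-\kappa/2,\qquad
\Delta f_y=2\pi\sigma_y-\kappa/2,\label{e:lap}\\
0<\sigma_y\le\min(1,4k_y),\qquad \int\sigma_y=1,\qquad \int k_y\le\pi/2,\label{e:k}\\
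|f_y-\log d(\cdot,y)|\le C,\qquad
|\nabla^jf_y|\le C\,d(\cdot,y)^{-j}\quad(j=1,2,3).\label{e:f}
\end{gather}
For \eqref{e:k}, note that $\sigma_y\le(1+s)^{-3}$ and
$k_y\ge\frac14(1+s)^{-2}$.

For a signed measure $\nu$ on $B$, let $\varphi_\nu=\int f_y\,d\nu(y)$ and
\[
\Phi=\beta\sum_{i<j}\log|x_i-x_j|+\beta\sum_{i=1}^n(\varphi_\nu-Q)(x_i),\qquad
Z_n(\nu)=\frac1{n!}\int_{M^n}e^\Phi .
\]
The symbols $\E$ and $\Var$ refer to the probability density proportional to
$e^\Phi$, and $\rho$ is its one-particle density, with $\int\rho=n$. The lemmas
below hold uniformly when $|n-N|$ and the total variation $\|\nu\|$ stay below
an arbitrary fixed bound. We may therefore enlarge that bound, and also
$\theta<1$, finitely many times.

Define the effective background $b$ by
$2\pi b=n\kappa/2+\Delta Q-\Delta\varphi_\nu$. By \eqref{e:lap},
\begin{equation}\label{e:b}
|b-1|\le C/N+\int\sigma_y\,d|\nu|(y).
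\end{equation}
The quantities to be controlled are
\[
F_n(\nu)=\frac1\beta\log Z_n(\nu)+\frac12\int\varphi_\nu\,d\nu-\int Q\,d\nu,\qquad
V_{n,\nu}(y)=\int f_y\,\rho+\varphi_\nu(y)-Q(y).
\]
The second is the mean total potential felt by a smeared charge. For another
signed measure $\tau$, differentiation gives
\begin{equation}\label{e:der}
\frac{d}{dt}F_n(\nu+t\tau)=\int V_{n,\nu+t\tau}\,d\tau,\qquad
\frac{d^2}{dt^2}F_n(\nu+t\tau)
=\beta\Var\Big(\sum_i\varphi_\tau(x_i)\Big)+\int\varphi_\tau\,d\tau,
\end{equation}
where the variance is taken at $\nu+t\tau$.

\begin{lemma}\label{l:rho}
We have $\rho\le C$ on $M$ and $\rho\ge c$ on $B$.
\end{lemma}

\begin{proof}
Let $H_j(x)=\sum_{i\ne j}\log|x-x_i|+\varphi_\nu(x)-Q(x)$. Moving the particle
$x_j$ to $y$ multiplies $e^\Phi$ by $\ell_j^{\,\beta}$, where
$\ell_j=e^{H_j(y)-H_j(x_j)}$.

For the upper bound, we use $\Delta k_y=2\pi(\sigma_y-\delta_y)$ and
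$\Delta H_j\ge2\pi\sum_{i\ne j}\delta_{x_i}-C$. Green's identity gives
\[
H_j(y)=\int H_j\sigma_y-\frac1{2\pi}\int k_y\,\Delta H_j
\le\int H_j\sigma_y-\sum_{i\ne j}k_y(x_i)+C .
\]
By Jensen's inequality,
$e^{\beta H_j(y)}\le Ce^{-\beta\sum_{i\ne j}k_y(x_i)}\int e^{\beta H_j}\sigma_y$.
Multiply by the Boltzmann weight of the other particles, integrate over them,
and sum over $j$. With $Y=\sum_i\sigma_y(x_i)$, this and \eqref{e:k} give
\[
\rho(y)\le C\,\E\sum_j\sigma_y(x_j)\,e^{-\beta\sum_{i\ne j}k_y(x_i)}
\le C\,\E\big[Ye^{-\beta(Y-1)/4}\big]\le C .
\]

For the lower bound, fix $y\in B$. We claim that there is $c_0>0$ such that,
with $\eta(x)=e^{-c_0|x-y|^2}$, almost every configuration satisfies
\begin{equation}\label{e:lag}
\sum_j\eta(x_j)^2\,\ell_j\ge c .
\end{equation}

On the sphere, take a stereographic coordinate $z$ that vanishes at $y$, so that
\begin{equation}\label{e:stereo}
|x-x'|=\frac{2R\,|z-z'|}{(1+|z|^2)^{1/2}(1+|z'|^2)^{1/2}} .
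\end{equation}
Lagrange interpolation of the constant $1$ gives
$1=\sum_j\prod_{i\ne j}z_i/(z_i-z_j)$. Hence
\[
1\le\sum_j\Big(1-\frac{|x_j-y|^2}{4R^2}\Big)^{(n-1)/2}
e^{\varphi_\nu(x_j)-\varphi_\nu(y)}\,\ell_j .
\]
Since $n\asymp R^2$ and $\varphi_\nu$ is $C$-Lipschitz, \eqref{e:lag} follows.

In the plane $\mathbb C$, interpolate instead
$P(x)=\sum_{l<n}(\pi\bar yx)^l/l!$. Let $\varepsilon$ be the probability that a
Poisson variable of mean $\pi|y|^2\le\theta^2N$ is at least $n$. Then
$\varepsilon\le e^{-cN}$ and $P(y)e^{-2Q(y)}=1-\varepsilon$, so
\[
1-\varepsilon\le\sum_j|P(x_j)|\,e^{-Q(x_j)-Q(y)}\,
e^{\varphi_\nu(x_j)-\varphi_\nu(y)}\,\ell_j .
\]
Moreover,
\[
|P(x)|\,e^{-Q(x)-Q(y)}\le
\min\big(e^{-\pi|x-y|^2/2}+\sqrt\varepsilon,\ e^{-\pi(|x|-|y|)^2/2}\big)
\le Ce^{-c|x-y|^2}.
\]
The first entry of the minimum comes from the Cauchy--Schwarz inequality for
the tail of the exponential series, and we use it for $|x|\le3R$. The second
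comes from $|P(x)|\le e^{\pi|x||y|}$, and we use it for $|x|>3R$. Again
\eqref{e:lag} follows.

By \eqref{e:lag}, some $j$ satisfies $\eta(x_j)\ell_j\ge c/\sum_i\eta(x_i)$.
The property of $\ell_j$ noted at the start, and then Jensen's inequality, give
\[
\rho(y)\int\eta^\beta=\E\sum_j\big(\eta(x_j)\ell_j\big)^\beta
\ge c\,\E\Big(\sum_i\eta(x_i)\Big)^{-\beta}
\ge c\Big(\int\eta\rho\Big)^{-\beta}.
\]
The upper bound on $\rho$ completes the proof.
\end{proof}

One consequence is that smearing costs only a bounded factor. If $\mu$ is a
positive measure of bounded mass, then Jensen's inequality, $\rho\le C$ and
\eqref{e:k} give
\begin{equation}\label{e:smear}
c\le\E\exp\Big(-\beta\sum_i\int k_y(x_i)\,d\mu(y)\Big)\le1 .
\end{equation}
Another is that integer charges are screened.

\begin{lemma}\label{l:int}
For $y,y'\in B$,
\begin{gather}
F_{n-1}(\nu+\delta_y)=F_n(\nu)+O(1),\qquad
F_n(\nu+\delta_y-\delta_{y'})=F_n(\nu)+O(1),\label{e:per}\\
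|V_{n,\nu}(y)-V_{n,\nu}(y')|\le\log d(y,y')+C .\label{e:rough}
\end{gather}
\end{lemma}

\begin{proof}
By the definition of $\rho$,
\[
\rho(y)=e^{\beta(\varphi_\nu(y)-Q(y))}\,\frac{Z_{n-1}(\nu+\delta_y)}{Z_n(\nu)}\;
\E'e^{-\beta\sum_ik_y(x_i)},
\]
where $\E'$ refers to $(n-1,\nu+\delta_y)$. By Lemma~\ref{l:rho} and
\eqref{e:smear}, the product of the first two factors on the right is
$\asymp1$. This product equals
$\exp\beta[F_{n-1}(\nu+\delta_y)-F_n(\nu)-f_y(y)/2]$, which proves the first
relation in \eqref{e:per}. Both sides of the second relation then equal
$F_{n+1}(\nu-\delta_{y'})+O(1)$.

Now take $\tau=\delta_y-\delta_{y'}$. By Taylor's formula and \eqref{e:per},
\begin{equation}\label{e:taylor}
V_{n,\nu}(y)-V_{n,\nu}(y')
+\int_0^1(1-t)\frac{d^2}{dt^2}F_n(\nu+t\tau)\,dt=O(1).
\end{equation}
Dropping the variance in \eqref{e:der}, we see that the second derivative is at
least $-2\log d(y,y')-C$. This gives one half of \eqref{e:rough}, and
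exchanging $y$ and $y'$ gives the other.
\end{proof}

The next lemma shows that the variance just dropped cancels the logarithm. Its
proof needs the rough bound \eqref{e:rough} as an input.

\begin{lemma}\label{l:var}
Let $\tau=\delta_y$ or $\tau=\delta_y-\delta_{y'}$, with $y,y'\in B$. Then
\[
\beta\Var\Big(\sum_i\varphi_\tau(x_i)\Big)+\int\varphi_\tau\,d\tau
\ge\tau(M)^2\log R-C .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a Bochner--Kodaira identity.}
Let $u$ be a smooth vector field of compact support on $M$. On $M^n$ put
$U=(u(x_1),\dots,u(x_n))$ and $S_u=U\cdot\nabla\Phi+\Div U$. Integration by
parts gives
\begin{equation}\label{e:ibp}
\E[GS_u]=-\E[U\cdot\nabla G].
\end{equation}
We use this for $G=1$, for $G=\sum_i\varphi_\tau(x_i)$ and for $G=S_u$.
Coincident particles cause no difficulty. Indeed,
$U\cdot\nabla\log|x_i-x_j|=(u(x_i)-u(x_j))\cdot(x_i-x_j)/|x_i-x_j|^2$ is
bounded, and so is its derivative along $U$. The coincidence set has
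codimension two, so it produces no boundary term.

Take $G=S_u$ and write
$U\cdot\nabla S_u=\Hess\Phi(U,U)+(\nabla_UU)\cdot\nabla\Phi+U\cdot\nabla\Div U$.
Treat the middle term by \eqref{e:ibp} for the field $\nabla_uu$ with $G=1$.
Since $\Div(\nabla_uu)-u\cdot\nabla\Div u=\tr\big((\nabla u)^2\big)+\kappa|u|^2$,
we obtain
\[
\E S_u^2=-\E\Hess\Phi(U,U)+\int\rho\,\Big(\tr\big((\nabla u)^2\big)+\kappa|u|^2\Big).
\]
Add the same identity for $Ju$, where $J$ is the rotation by a right angle. As
$M^n$ is K\"ahler, we have in complex coordinates
\[
\Hess\Phi(U,U)+\Hess\Phi(JU,JU)=4\sum_{i,j}u_i\bar u_j\,\partial_i\bar\partial_j\Phi .
\]
The terms with $i\ne j$ vanish, because $\log|z_i-z_j|$ is pluriharmonic away
from $z_i=z_j$ and the other factors in \eqref{e:stereo} each depend on one
particle. The diagonal terms add up to $\sum_i|u(x_i)|^2\Delta_i\Phi$, and
$\Delta_i\Phi=-\beta(2\pi b(x_i)-\kappa/2)$ away from coincidences. Dropping
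$\E S_{Ju}^2\ge0$, we arrive at a bound involving only the one-particle density:
\begin{equation}\label{e:boch}
\E S_u^2\le\int\rho\,\big(2\pi\beta\,b\,|u|^2+2|\nabla u|^2+2\kappa|u|^2\big).
\end{equation}

\emph{Step 2: a lower bound for the variance.}
On the sphere let $\chi=1$. In the plane fix $\theta<\theta_1<\theta_2<1$, and
let $0\le\chi\le1$ be smooth, equal to $1$ for $|x|\le\theta_1R$ and to $0$ for
$|x|\ge\theta_2R$, with $|\nabla^j\chi|\le CR^{-j}$ for $j=1,2$. Choose
\[
G=\sum_i\varphi_\tau(x_i),\qquad u=\chi\nabla\varphi_\tau,\qquad
\lambda=\frac1{2\pi\beta}.
\]
Expanding $\E(G-\E G+\lambda S_u)^2\ge0$ with \eqref{e:ibp} gives
$\Var G\ge2\lambda\int\rho\chi|\nabla\varphi_\tau|^2-\lambda^2\,\E S_u^2$.
By \eqref{e:f} and \eqref{e:b}, the quantities $\sup|\nabla\varphi_\tau|$,
$\int|\nabla u|^2$, $\kappa\int|u|^2$ and $\int\chi|b-1|$ are bounded. Using
\eqref{e:boch}, $\rho\le C$ and $2\chi-\chi^2\ge\chi$, we get
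\begin{equation}\label{e:cr}
\beta\Var G\ge\frac1{2\pi}\int\rho\,\chi\,|\nabla\varphi_\tau|^2-C .
\end{equation}

\emph{Step 3: evaluation of the integral.}
Let $y,y'\in B$ be arbitrary, possibly equal, and put
$w=\chi\nabla f_y\cdot\nabla f_{y'}$. By \eqref{e:cr} and bilinearity, it
suffices to show that
\begin{equation}\label{e:w}
\int\rho\,w=2\pi\big(\log R-f_y(y')\big)+O(1).
\end{equation}

We first replace $\rho$ by $1$. The function $W(x)=V_{n,\nu}(x)-\int k_x\rho$
differs from $V_{n,\nu}$ by $O(1)$ and satisfies $\Delta W=2\pi(\rho-b)$. Write
$d=d(\cdot,y)$ and $d'=d(\cdot,y')$. On the support of $\chi$ we have
$|W-W(y)|\le Cd^{1/2}$, by \eqref{e:rough} with $\theta_2$ in place of $\theta$.
There we also have $R^{-1}\le C/d$, so \eqref{e:f} gives
$|\Delta w|\le C(d^{-3}d'^{-1}+d^{-1}d'^{-3})$. Therefore
\[
\Big|\int(\rho-b)\,w\Big|=\frac1{2\pi}\Big|\int\big(W-W(y)\big)\Delta w\Big|
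\le C\int\big(d^{-5/2}+d'^{-3}\big)\le C .
\]
Also $\int|b-1||w|\le C$ by \eqref{e:b}.

It remains to compute $\int w$. With $h=f_y-\log R$, integration by parts gives
\[
\int w=-2\pi\int\chi h\,\sigma_{y'}+\frac\kappa2\int\chi h
-\int h\,\nabla\chi\cdot\nabla f_{y'} .
\]
The second term occurs only on the sphere, where $\int|h|\le CR^2$. The third
occurs only in the plane, where $|h|\le C$ and $|\nabla f_{y'}|\le C/R$ on the
support of $\nabla\chi$. Both terms are thus $O(1)$. Finally, $\chi h$ is
$C$-Lipschitz and $\sigma_{y'}$ has a bounded first moment about $y'$, so the
first term is $-2\pi h(y')+O(1)$. This proves \eqref{e:w}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:screen}]
By Lemma~\ref{l:var}, the second derivative in \eqref{e:taylor} is at least
$-C$. Hence \eqref{e:rough} improves to
\[
|V_{n,\nu}(y)-V_{n,\nu}(y')|\le C\qquad(y,y'\in B).
\]
Integrating the first formula of \eqref{e:der} along the segment from $\nu$ to
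$\nu'$, we conclude that
\begin{equation}\label{e:main}
|F_n(\nu)-F_n(\nu')|\le C\|\nu-\nu'\|\qquad\text{if }\nu(M)=\nu'(M).
\end{equation}
For $\nu=\sum_aq_a\delta_{y_a}$, the bound \eqref{e:f} and the bound
\eqref{e:smear} with $\mu=\nu$ show that
\[
\beta^{-1}\log\cZ_n(q;y)=F_n(\nu)+O(1).
\]
Suppose that $n\ge n'$ and choose a point $y_0\in B$. By \eqref{e:per},
$F_n(\nu)=F_{n'}(\nu+(n-n')\delta_{y_0})+O(1)$. The last measure has the same
mass as $\sum_aq'_a\delta_{y'_a}$, so \eqref{e:main} proves \eqref{e:screen}.

For \eqref{e:FH}, we may now place all the charge at $y_0$. The mean of
$\log|\cdot-y_0|$ over the sphere is $A=\log(2R/\sqrt e)$. When $\nu=0$ the
density is constant by symmetry, so $V_{n,0}=nA+O(1)$. Taylor's formula and
Lemma~\ref{l:var} with $\tau=\delta_{y_0}$ give, for bounded $t$ of either sign,
\begin{equation}\label{e:low}
F_n(t\delta_{y_0})\ge F_n(0)+A(nt+t^2/2)-C .
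\end{equation}
Thus $g(t)=F_N(t\delta_{y_0})-F_N(0)-A(Nt+t^2/2)$ is at least $-C$. Fix an
integer $T\ge\Lambda$. By \eqref{e:per},
\[
F_N(T\delta_{y_0})-F_N(0)=F_{N+T}(0)-F_{N+T}(-T\delta_{y_0})+O(1),
\]
so \eqref{e:low} with $n=N+T$ and $t=-T$ gives $g(T)\le C$. Since $g(0)=0$, and
$g''\ge-C$ by Lemma~\ref{l:var}, we have $g\le C$ on $[0,T]$.
\end{proof}

We turn finally to property (B), working in the plane with
$\Psi_m=\prod_{i<j}(x_i-x_j)^m\prod_ie^{-mQ(x_i)}$. Fix an integer $p\ge1$. A
vortex of order $p$ at $\zeta$ multiplies $\Psi_m$ by $\prod_i(x_i-\zeta)^p$,
so it is a test charge $q=p/m$. Let $\mathcal N(r)$ be the number of particles
in the disc $|x|\le r$. For two vortices at $\pm\zeta$, with
$\zeta=re^{i\alpha}$, the state and the Berry phase of an exchange are
\[
\Psi^\zeta=\prod_i(x_i^2-\zeta^2)^p\,\Psi_m,\qquad
\Gamma(r)=i\int_0^\pi
\frac{\langle\Psi^\zeta,\partial_\alpha\Psi^\zeta\rangle}{\|\Psi^\zeta\|^2}\,d\alpha .
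\]
The expected charge and statistics go back to Laughlin \cite{Laughlin},
Halperin \cite{Halperin}, and Arovas, Schrieffer and Wilczek \cite{ASW}. A
fractional charge can be sharp only if it is measured with a soft boundary
\cite{KS}, so we average over the radius. For $1\le r_1<r_2\le\theta R$ with
$L=\log(r_2/r_1)\ge1$, put
\[
[h]=\frac1L\int_{r_1}^{r_2}h(r)\,\frac{dr}r .
\]

\begin{theorem}\label{t:any}
Let $m\ge1$ be any integer, and let $\E_p$ be the expectation in the state with
one vortex of order $p$ at the origin. Uniformly in $N$, $r_1$ and $r_2$,
\[
\E_p\Big|\big[\mathcal N(r)-\pi r^2\big]+\frac pm\Big|\le\frac C{\sqrt L},
\qquad\qquad
\Big|\big[\Gamma(r)+2\pi^2p\,r^2\big]-\frac{\pi p^2}m\Big|\le\frac CL .
\]
\end{theorem}

\begin{proof}
Let $\omega_j$ be the uniform probability measure on the circle $|y|=r_j$, and
put $\tau=\omega_2-\omega_1$ and $\nu=q\delta_0$. By Newton's theorem, the
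function $h(x)=\int\log|x-y|\,d\tau(y)$ equals
$\log\max(|x|,r_2)-\log\max(|x|,r_1)$. Hence
\[
\sum_ih(x_i)=L[\mathcal N(r)],\qquad \int Q\,d\tau=L[\pi r^2],\qquad
h(0)=L,\qquad \int h\,d\tau=-L .
\]
The difference $\varphi_\tau-h=\int k_y\,d\tau(y)$ is bounded in $L^\infty$ and
in $L^1$. Set $X=\sum_i\varphi_\tau(x_i)-\int Q\,d\tau+qL$. For $|t|\le1$,
\eqref{e:main} gives $F_N(\nu+t\tau)=F_N(\nu)+O(1)$. Written out, this says
\[
\log\E\,e^{\beta tX}=\beta t^2L/2+O(1),
\]
where $\E$ refers to $(N,\nu)$. Taking $t=\pm L^{-1/2}$ gives
$\E|X|\le C\sqrt L$. Since $\rho\le C$, replacing $\varphi_\tau$ by $h$ changes
$\E|X|$ by $O(1)$. By \eqref{e:smear}, $\E_p\le C\,\E$ on nonnegative functions.
Dividing by $L$ proves the first bound.

The state $\Psi^\zeta$ is holomorphic in $\zeta$, and its norm depends only on
$r$. Therefore
\[
\Gamma(r)=-\frac\pi2\,r\frac{d}{dr}\log\|\Psi^\zeta\|^2 .
\]
By \eqref{e:screen}, there is a number $c_N$, independent of $r$, such that
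\[
\log\|\Psi^\zeta\|^2=c_N+2\pi p\,r^2-\frac{2p^2}m\log r+\epsilon(r),\qquad
|\epsilon(r)|\le C\quad(1\le r\le\theta R).
\]
It follows that
$[\Gamma(r)+2\pi^2p\,r^2]-\pi p^2/m=-\pi\big(\epsilon(r_2)-\epsilon(r_1)\big)/(2L)$,
which proves the second bound.
\end{proof}

The term $-2\pi^2p\,r^2$ in $\Gamma$ is the Aharonov--Bohm phase. What remains
for elementary vortices is the statistical phase $\pi/m$. The first bound
involves only the modulus of the wave function, so it holds in every gauge. For
$p=m$ it says that the vortex expels exactly one particle, and hence that a
particle bound to it is neutral. This is the counterpart, for the Laughlin
state, of the neutrality that Ref.~\cite{Ito} discusses for electrons at half
filling.

Our results concern the Laughlin wave functions themselves. They do not cover
the half-filled Fermi liquid or the exact ground state of the Coulomb
Hamiltonian. We have also not shown that $d(x,y)^{m/2}\gamma(x,y)$ has a limit,
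or that the average over $r$ can be removed from the exchange phase. The latter
presumably requires information on the phase of the plasma, since our estimates
hold equally at low temperatures, where the plasma is expected to freeze.

\end{document}
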